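\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\Ha}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Interpenetration of matter in three-dimensional elasticity]{Interpenetration of matter in three-dimensional elasticity: the sharp growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

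\begin{abstract}
We determine when invertibility almost everywhere excludes the interpenetration of matter. For stored energies that behave like $|F|^p+(\det F)^{-a}$ in three dimensions, it does so if and only if $3/p+1/a\le1$. In this range, every almost everywhere invertible deformation of finite energy is a locally uniform limit of embeddings; no boundary conditions are needed. Outside this range, there are smooth pure displacement problems in which every minimizer pulls two linked material loops apart. For neo-Hookean and Mooney--Rivlin materials, such boundary data exist for bodies of any shape. As applications we obtain a Lavrentiev gap with smooth data and continuous deformations, and a non-interpenetration theorem for plates in the membrane scaling.
\end{abstract}
\maketitle

\section*{Introduction}

A variational model of an elastic body needs a class of deformations that is large enough to contain minimizers and small enough to keep matter from passing through itself. Injectivity is lost under weak limits. Since the work of Ball \cite{Ball81} and of Ciarlet and Ne\v cas \cite{CN}, it has therefore been customary to require invertibility almost everywhere instead. When cavities can form, one adds condition (INV) of M\"uller and Spector \cite{MS}.

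These conditions neglect sets of measure zero, whereas interpenetration is a topological event. One has to ask whether they do what they were introduced for. Olbermann and Runa \cite{OR} gave a positive answer for thin plates of small energy: almost everywhere invertible deformations with energy $O(h^{1+\e})$ per unit thickness cannot converge, as the thickness $h$ tends to zero, to a surface that crosses itself. Here we answer the question for the three-dimensional theory itself, with no assumption of thinness or of small energy. In the spirit of \cite{Pantz,BCHK}, we regard a deformation as free of interpenetration if it can be approximated locally uniformly by embeddings. This permits contact and forbids crossing.

Consider the model energy density
\begin{equation}\label{model}
W(F)=|F|^p+(\det F)^{-a},\qquad \det F>0 .
\end{equation}
If $3/p+1/a<1/2$, then almost everywhere invertible maps of finite energy are open, and hence injective \cite{VM}; see also \cite{Ball81}. On the other hand, Almi, Kr\"omer and Molchanova \cite{AKM} showed that two parts of a body with free boundary can cross after pinching their cross-sections. Their construction requires $2/p+1/a\ge1$. They posed the problem of finding the sharp conditions on $W$ under which all almost everywhere invertible deformations are limits of homeomorphisms.

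We show that the dividing line is
\[
\frac3p+\frac1a=1 .
\]
On and below this line, invertibility almost everywhere is equivalent to the absence of interpenetration (Theorem~\ref{thm:pos}). Above it, interpenetration occurs even in global minimizers, and even if the whole boundary of a smooth star-shaped body is clamped by a smooth diffeomorphism (Theorem~\ref{thm:neg}). Condition (INV) does not prevent this. The common compressible models of rubber lie above the line, and for neo-Hookean and Mooney--Rivlin materials the body may have any shape (Theorem~\ref{thm:rubber}). The problem in \cite{AKM} is phrased for Sobolev convergence. Our negative result covers both weak Sobolev and uniform convergence, while our positive result is proved for locally uniform convergence only.

Ball \cite{Ball02} asked whether the Lavrentiev phenomenon can occur when all deformations of finite energy are continuous. The examples in \cite{FHM} are planar and depend on a corner of the domain, and those in \cite{AKM} depend on self-contact of free boundaries. See \cite{BHMR} for a gap in the neo-Hookean model, whose deformations can be discontinuous. Our two theorems together give a gap in a pure displacement problem with smooth domain and smooth data (Corollary~\ref{cor:lav}).

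The results are stated in Section~\ref{sec:results}, and the tools we quote are collected in Section~\ref{sec:prelim}. Theorem~\ref{thm:pos} is proved in Section~\ref{sec:pos}. A capacity estimate shows that injectivity can fail only on a set of zero area, and such a set is then removed by methods of three-dimensional topology. In Section~\ref{sec:neg} we prove Theorem~\ref{thm:neg}, by collapsing two crossing discs onto a fractal curve. Section~\ref{sec:appl} contains the applications.

\medskip
\noindent{\bf Notation.} The letters $c,C$ denote positive constants whose values may differ between occurrences. We write $x=(x',x_3)\in\C\times\R=\R^3$ and $B_r=B(0,r)$. Lebesgue measure is denoted by $|\cdot|$, and two-dimensional Hausdorff measure by $\Ha^2$. An \emph{embedding} of an open or compact set is a continuous injective map, and PL means piecewise linear. Maps in $W^{1,p}$ with $p>3$ are identified with their continuous representatives.

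\section{Statement of results}\label{sec:results}

\subsection{Brouwer degree and linked curves}\label{sec:degree}
We use the Brouwer degree of continuous maps from relatively compact open subsets of oriented $3$-manifolds to $\R^3$. It is additive and homotopy invariant, and it vanishes at values that are not attained. At a point where a map has an invertible differential, its local degree is the sign of the Jacobian. An injective map has local degree $\pm1$.

Let $\Omega\subset\R^3$ be open. Two smooth simple closed curves $\gamma_+,\gamma_-$ in $\Omega$ form a \emph{Hopf pair in $\Omega$} if $\gamma_+$ bounds a smoothly embedded closed disc $D\subset\Omega$ which $\gamma_-$ meets exactly once, transversally and at an interior point $x_0$. We will use the invariance of linking in the following form:
\begin{equation}\label{link}
\begin{gathered}
\text{no embedding $e$ of a neighbourhood of $D\cup\gamma_-$ into $\R^3$}\\
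\text{maps $\gamma_+$ and $\gamma_-$ into disjoint closed half-spaces.}
\end{gathered}
\end{equation}
Indeed, otherwise the map $(x,t)\mapsto e(x)-e(\gamma_-(t))$ on $D\times S^1$ would have degree $0$ at the origin, since its boundary values would lie in a half-space not containing the origin. But this map has exactly one zero. Near that zero, subtracting $s(\gamma_-(t)-x_0)$, $0\le s\le1$, from both arguments of $e$ deforms it without new zeros into the injective map $e(x_0+x-\gamma_-(t))-e(x_0)$. So its degree is $\pm1$.

\subsection{Invertibility almost everywhere and the example by Bing}

\begin{definition}[\cite{Ball81,MS}]
A map $u:\Omega\to\R^3$ is \emph{invertible almost everywhere} if it is injective on a subset of full measure.
\end{definition}

For $u\in W^{1,p}$ with $p>3$ and $\det\nabla u>0$ a.e., this is the Ciarlet--Ne\v cas condition, and it implies (INV) by the degree formula \eqref{degree} below. Nevertheless such maps can change the topology of a body.

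To see this, take a bi-Lipschitz map from a square onto the disc of radius $\pi$, followed by the exponential map of $S^2$. The boundary of the square goes to a point. We obtain a Lipschitz map from the torus onto the sphere that collapses a figure eight and is injective elsewhere. Its Jacobian is comparable to the distance from the figure eight. The product with an interval is a Lipschitz deformation of a toroidal shell onto a spherical shell. It is invertible almost everywhere, and $(\det\nabla u)^{-a}$ is integrable for all $a<1$.

Bing \cite{Bing} used this collapse to construct a map of $\R^3$ onto itself that has connected fibres and sends two linked circles to two points. Kangasniemi and Onninen \cite{KO} gave a locally Lipschitz version whose distortion $|\nabla u|^3/\det\nabla u$ is in $L^q_{\rm loc}$ for $q<1/2$, and they studied the homology of the fibres of such maps. The shell shows that fibres containing loops are compatible with every $q<1$. We will construct a different version of Bing's map, and we use no result of \cite{KO}.

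\subsection{Interpenetration}

\begin{definition}\label{def:nonint}
A continuous map $u:\Omega\to\R^3$ is \emph{non-interpenetrating} if for every compact $\Omega'\subset\Omega$ and every $\e>0$ there is an embedding $e$ of a neighbourhood of $\Omega'$ into $\R^3$ with $|e-u|<\e$ on $\Omega'$.
\end{definition}

The next definition describes a concrete way of violating this property. It also applies to discontinuous maps.

\begin{definition}\label{def:unlink}
A map $u\in W^{1,2}(\Omega,\R^3)$ \emph{unlinks} if there are closed curves $\gamma_\pm$, sets $T_\pm\subset\R^3$ of positive measure and disjoint closed half-spaces $H_\pm$ such that
\begin{itemize}
\item[(i)] $\gamma_++z_+$ and $\gamma_-+z_-$ form a Hopf pair in $\Omega$ for all $z_\pm\in T_\pm$;
\item[(ii)] $u(\gamma_\pm(t)+z)\in H_\pm$ for a.e.\ $(t,z)\in S^1\times T_\pm$.
\end{itemize}
\end{definition}

A map that unlinks is neither non-interpenetrating nor a weak limit of Sobolev homeomorphisms; see Lemma~\ref{lem:loops}.

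\subsection{Statement of the main theorems}

\begin{theorem}\label{thm:pos}
Let $3<p\le\infty$ and $0<a<\infty$ satisfy
\begin{equation}\label{sub}
\frac3p+\frac1a\le1 .
\end{equation}
Let $\Omega\subset\R^3$ be open, and let $u\in W^{1,p}_{\rm loc}(\Omega,\R^3)$ with $\det\nabla u>0$ a.e.\ and $(\det\nabla u)^{-a}\in L^1_{\rm loc}(\Omega)$. Then $u$ is invertible almost everywhere if and only if it is non-interpenetrating. In this case the set
\[
\Sigma=\{x\in\Omega:\ u(x)=u(\bar x)\text{ for some }\bar x\in\Omega\setminus\{x\}\}
\]
satisfies $\Ha^2(\Sigma)=0$.
\end{theorem}

For a bounded open set $\Omega$ and a smooth orientation-preserving diffeomorphism $b$ of $\R^3$, we put
\[
\A_b=\{u\in b+W^{1,2}_0(\Omega,\R^3):\ \det\nabla u>0\text{ a.e., $u$ is invertible a.e.}\}
\]
and $E(u)=\int_\Omega W(\nabla u)\dd x$.

\begin{theorem}\label{thm:neg}
Let $2\le p<\infty$ and $0<a<\infty$ satisfy
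\begin{equation}\label{super}
\frac3p+\frac1a>1 .
\end{equation}
Let $W\ge0$ be continuous on $\{\det F>0\}$, with
\begin{equation}\label{growth}
c|F|^2-C\le W(F)\le C\big(1+|F|^p+(\det F)^{-a}\big).
\end{equation}
Then there are $\kappa>0$ and $s>3$ with the following property. For every $\e>0$ there exist a bounded star-shaped domain $\Omega$ with smooth boundary and a smooth orientation-preserving diffeomorphism $b$ of $\R^3$ such that
\begin{itemize}
\item[(i)] some $\Phi\in\A_b\cap W^{1,s}(\Omega,\R^3)$ has $E(\Phi)<\e$;
\item[(ii)] every $u\in\A_b$ with $E(u)\le\kappa$ unlinks.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The maps in Theorem~\ref{thm:pos} need not be injective or open. An example going back to \cite{Ball81} is $u(x)=(x',|x'|x_3)$, which is locally Lipschitz and admits every $a<2$.
\item We do not know whether the embeddings in Theorem~\ref{thm:pos} can be chosen bounded in $W^{1,p}$. The approximation theorem of \cite{OAI} concerns maps that are already homeomorphisms.
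\item The map $\Phi$ in Theorem~\ref{thm:neg} is H\"older continuous and satisfies (INV). So the conclusion persists if continuity or (INV) is added to the definition of $\A_b$.
\end{enumerate}
\end{remark}

\section{Preliminaries}\label{sec:prelim}

We will use several times the following fact. If $\Ha^2(Z)=0$ and $\Gamma$ is a countable union of Lipschitz curves, then
\begin{equation}\label{miss}
(\Gamma+z)\cap Z=\emptyset\qquad\text{for a.e.\ }z\in\R^3 .
\end{equation}
Indeed, $Z-\Gamma$ is a countable union of Lipschitz images of $Z\times[0,1]$, which has zero three-dimensional Hausdorff measure.

\begin{lemma}\label{lem:loops}
\begin{itemize}
\item[(i)] Let $\gamma$ be a smooth closed curve, $U$ open and $T$ measurable with $\gamma+T\subset U$. There is a constant $C_\gamma$, depending only on $\gamma$, such that for all $w\in W^{1,2}(U)$,
\begin{equation}\label{trace}
\int_T\esssup_t|w(\gamma(t)+z)|^2\dd z\le C_\gamma\|w\|_{L^2(U)}\|w\|_{W^{1,2}(U)} .
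\end{equation}
\item[(ii)] Suppose that $u$ unlinks. Then $u$ has no non-interpenetrating representative, and $u$ is not a weak $W^{1,2}$-limit of embeddings of $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For smooth $w$, the maximum of $|w|^2$ on $\gamma+z$ is at most $C_\gamma\int_{\gamma+z}(|w|^2+|w||\nabla w|)$. Integration over $z$ and approximation give (i).

If $u$ is continuous and unlinks, then it maps the curves of some Hopf pair into disjoint closed half-spaces. So does every map that is uniformly close to $u$ on these curves, and \eqref{link} applies. Now let embeddings $e_k$ converge weakly to $u$. We may assume that $T_\pm$ are compact. By \eqref{trace} and Rellich's theorem, a subsequence converges to $u$ in $L^\infty(\gamma_\pm+z)$ for a.e.\ $z\in T_\pm$. This again contradicts \eqref{link}.
\end{proof}

\subsection{Results quoted from the literature}
Let $u\in W^{1,p}_{\rm loc}(\Omega,\R^3)$ with $p>3$ and $J:=\det\nabla u>0$ a.e. Then $u$ is differentiable a.e.\ and maps null sets to null sets. For measurable $A\subset\Omega$ and open $G\Subset\Omega$,
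\begin{align}
\int_AJ\dd x&=\int_{\R^3}\#\big(A\cap u^{-1}(y)\big)\dd y,\label{area}\\
\deg(u,G,y)&=\#\big(G\cap u^{-1}(y)\big)\qquad\text{for a.e.\ }y\notin u(\partial G);\label{degree}
\end{align}
see \cite[Chapter 5]{FG}. Thus $u$ is invertible a.e.\ if and only if a.e.\ $y$ has at most one preimage. In that case $\int_AJ=|u(A)|$, and the images of disjoint sets intersect in a null set.

A compact subset of $\R^3$ of zero $1$-capacity is $\Ha^2$-null \cite[Section 5.6.3]{EG}.

A nonempty compact set in $\R^3$ is \emph{cell-like} if it can be contracted to a point within each of its neighbourhoods. The following statement combines the approximation of cell-like maps by homeomorphisms with the PL approximation of homeomorphisms.

\begin{theorem}[{\cite{Arm}, \cite[Theorem A]{Sieb}, \cite[Chapter 36]{Moise}}]\label{thm:CE}
Let $u:U\to V$ be a proper continuous surjection between open subsets of $\R^3$, all of whose fibres are cell-like. For every continuous $\eta:U\to(0,\infty)$ there is a PL homeomorphism $v$ of $U$ onto $V$ with $|v-u|<\eta$.
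\end{theorem}

\begin{theorem}[{Dehn's lemma, see \cite[Chapter 4]{Hempel}}]\label{thm:Dehn}
Let $Y$ be a PL $3$-manifold. A simple closed PL curve in $\partial Y$ that is null-homotopic in $Y$ bounds a properly embedded PL disc in $Y$.
\end{theorem}

Finally, by Alexander's theorem a PL or smooth $2$-sphere in $\R^3$ bounds a PL or smooth ball, respectively \cite{Moise,Hatcher}. Every diffeomorphism of $S^2$ extends to a diffeomorphism of the ball \cite{Smale}.

\section{Proof of Theorem~\ref{thm:pos}}\label{sec:pos}

In Lemmas~\ref{lem:fibres} and \ref{lem:cell} and in Proposition~\ref{prop:area}, $u$ satisfies the hypotheses of Theorem~\ref{thm:pos} and is invertible a.e. We first show that $\Sigma$ has zero area; this is the only place where \eqref{sub} enters. It follows that the compact fibres of $u$ are cell-like, so that Theorem~\ref{thm:CE} removes them. The remaining fibres are removed with Dehn's lemma.

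\begin{lemma}\label{lem:fibres}
Suppose that $u^{-1}(y)$ has a compact connected component $F$. Then $u^{-1}(y)=F$. For every neighbourhood $U'$ of $F$ there is an open ball $B\ni y$ with $B\subset u(\Omega)$ and $u^{-1}(B)\Subset U'\cap\Omega$.
\end{lemma}

\begin{proof}
A compact component of a locally compact Hausdorff space has arbitrarily small neighbourhoods that are both compact and open. Hence there is an open set $G$ with $F\subset G\Subset U'\cap\Omega$ and $y\notin u(\partial G)$. Let $B\ni y$ be an open ball that misses $u(\partial G)$. The nonempty open set $G\cap u^{-1}(B)$ has an image of positive measure. By \eqref{degree}, the constant value of $\deg(u,G,\cdot)$ on $B$ is positive, and so $B\subset u(G)$. The open set $u^{-1}(B)\setminus\overline G$ is mapped into $u(G)$. Its image is therefore null, and the set is empty. Thus $u^{-1}(B)\subset G$. Since $U'$ was arbitrary, $u^{-1}(y)=F$.
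\end{proof}

\begin{proposition}\label{prop:area}
$\Ha^2(\Sigma)=0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Reduction to fibres that cross a box. For a closed box $Q=Q'\times[t_0,t_1]\subset\Omega$, where $Q'$ is a rectangle, consider the compact set
\[
Y=\bigcap_{t_0\le t\le t_1}u(Q'\times\{t\}).
\]
If $x\in\Sigma$, then $\{x\}$ is not a component of its fibre, by Lemma~\ref{lem:fibres}. So this fibre contains nondegenerate continua arbitrarily close to $x$. After a permutation of the coordinates, $u(x)$ therefore belongs to the set $Y$ of some box with rational vertices. It suffices to prove $\Ha^2(u^{-1}(Y))=0$ for a fixed box.

Let $\theta=a/(a+1)$. By H\"older's inequality, every measurable $A\Subset\Omega$ satisfies
\begin{equation}\label{vol}
|A|\le|u(A)|^{\theta}\Big(\int_AJ^{-a}\dd x\Big)^{1-\theta}.
\end{equation}
Below, constants may depend on $u$ and $Q$, but not on $r$ or $y$.

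{\bf Step 2.} Estimate for one fibre. Let $y\in Y$, $A=Q\cap u^{-1}(B(y,r))$ and $w=(r-|u-y|)_+$. Denote the slices of $A$ by $A_t\subset Q'$. For a.e.\ $t$, the function $w(\cdot,t)$ belongs to $W^{1,p}(Q')$, vanishes outside $A_t$, and takes the value $r$ at some point $\xi_t$. The potential estimate \cite[Lemma 7.16]{GT} and H\"older's inequality give
\[
r\le Cr|A_t|+C\int_{A_t}\frac{|\nabla u(\xi,t)|}{|\xi-\xi_t|}\dd\xi
\le Cr|A_t|+C\|\nabla u(\cdot,t)\|_{L^p(A_t)}|A_t|^{\frac12-\frac1p}.
\]
We integrate in $t$. By \eqref{vol} we have $|A|\le Cr^{3\theta}$, so the first term can be absorbed for small $r$. This leaves
\begin{equation}\label{onefibre}
r\le C\|\nabla u\|_{L^p(A)}|A|^{\frac12-\frac1p}.
\end{equation}

{\bf Step 3.} The size of $Y$. Take a maximal family of disjoint balls of radius $r$ with centres in $Y$. Let $n$ be their number and put $m=nr^3$. The corresponding sets $A$ are disjoint, and their union has measure at most $Cm^\theta$ by \eqref{vol}. We sum \eqref{onefibre} and apply H\"older's inequality for sums:
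\[
nr\le Cn^{1/2}\|\nabla u\|_{L^p(Q)}\,m^{\theta(\frac12-\frac1p)}.
\]
Since $nr^2=m/r$, this means $m^{1-\theta(1-2/p)}\le Cr$. In particular $m\to0$ as $r\to0$. Condition \eqref{sub} is equivalent to $\theta(1-1/p)\ge1-\theta(1-2/p)$. Hence, for small $r$,
\begin{equation}\label{size}
m^{\theta(1-1/p)}\le Cr .
\end{equation}
By maximality, the $r$-neighbourhood $Y_r$ of $Y$ satisfies $|Y_r|\le Cm$.

{\bf Step 4.} The capacity of $u^{-1}(Y)$. Fix an open set $G\Subset\Omega$ and let $G_r=G\cap u^{-1}(Y_r)$. By \eqref{vol}, $|G_r|\to0$. Thus $\int_{G_r}J^{-a}\to0$, and a second application of \eqref{vol} gives $|G_r|=o(m^\theta)$. The function
\[
\varphi_r=\min\big\{1,\ 2(1-\dist(u,Y)/r)_+\big\}
\]
equals $1$ near $u^{-1}(Y)$ and vanishes on $G\setminus G_r$. By \eqref{size},
\[
\int_G|\nabla\varphi_r|\dd x\le\frac2r\|\nabla u\|_{L^p(G)}|G_r|^{1-1/p}\longrightarrow0 .
\]
So $\varphi_r\to0$ in $W^{1,1}(G)$. Every compact subset of $G\cap u^{-1}(Y)$ therefore has zero $1$-capacity and is $\Ha^2$-null.
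\end{proof}

In the next proof, the use of free fundamental groups to pass from homology to homotopy is modelled on McMillan \cite{McM}.

\begin{lemma}\label{lem:cell}
Every nonempty compact fibre $F=u^{-1}(y)$ is cell-like.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $B\ni y$ be an open ball with $u^{-1}(B)\Subset\Omega$, and let $U$ be the component of $u^{-1}(B)$ that contains the connected set $F$. We claim that every homomorphism $\pi_1(U)\to\Z$ is trivial.

Otherwise there are a smooth map $\vartheta:U\to S^1$ and a smooth loop $\gamma$ in $U$ such that $\vartheta\circ\gamma$ has degree $k\ne0$. Call a point good if $u$ is differentiable there with $J>0$. By Proposition~\ref{prop:area}, \eqref{miss} and Fubini's theorem, we may translate $\gamma$ slightly so that it misses $\Sigma$ and $\gamma(t)$ is good for a.e.\ $t$. Almost every $\omega\in S^1$ is then a regular value of both $\vartheta$ and $\vartheta\circ\gamma$, and is such that $\gamma$ meets $S=\vartheta^{-1}(\omega)$ only in good points. Fix such an $\omega$, and orient the surface $S$ by $\nabla\vartheta$. Since $u(S)$ is null, we can pick $y_0\in B\setminus u(S)$. Define $g_s:S\times S^1\to\R^3$ by
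\[
g_s(x,t)=(1-s)u(\gamma(t))+sy_0-u(x),\qquad 0\le s\le1 .
\]
Compact subsets of $B$ have compact preimages under $u$, and $S$ is closed in $u^{-1}(B)$. So the zeros of all $g_s$ lie in one compact set, and the degree of $g_s$ at $0$ does not depend on $s$. As $g_1$ has no zeros, this degree is $0$.

On the other hand, $\gamma$ misses $\Sigma$, so the zeros of $g_0$ are exactly the pairs $(\gamma(t),t)$ with $\gamma(t)\in S$. Since these points are good, the local degree at such a zero is the sign of $(\vartheta\circ\gamma)'(t)$. The local degrees add up to $k$, a contradiction.

{\bf Step 2.} Let $U'$ be an open neighbourhood of $F$. We have $\Ha^2(F)=0$, because $F$ is a point or a subset of $\Sigma$. By \eqref{miss} there are arbitrarily fine triangulations of $\R^3$ whose $1$-skeleton $\Gamma$ misses $F$. The set $\R^3\setminus\Gamma$ deformation retracts onto the dual graph $\Gamma^*$, and during the deformation each point stays in a tetrahedron containing it. Choose the triangulation fine enough, and then use Lemma~\ref{lem:fibres} to choose $B$ small enough. Then $U$ misses $\Gamma$, and the inclusion $U\subset U'$ is homotopic in $U'$ to a map $\varrho$ into a subgraph $\Gamma'\subset\Gamma^*\cap U'$.

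The group $\varrho_*\pi_1(U)$ is a subgroup of a free group, hence free. If it were nontrivial, it would map onto $\Z$, contrary to Step~1. Therefore $\varrho$ lifts to the universal cover of a component of $\Gamma'$. This cover is a tree, so $\varrho$ is null-homotopic. Thus $U$, and with it $F$, contracts in $U'$.
\end{proof}

The last ingredient is purely topological.

\begin{proposition}\label{prop:dehn}
Let $Z\subset\Omega$ be relatively closed with $\Ha^2(Z)=0$. Let $v:\Omega\to\R^3$ be continuous. Suppose that $v|_{\Omega\setminus Z}$ is a PL embedding and that $v(Z)\cap v(\Omega\setminus Z)=\emptyset$. Then $v$ is non-interpenetrating.
\end{proposition}

\begin{proof}
In this proof $C$ denotes numerical constants.

{\bf Step 1.} Decomposition into handles. Let $L\subset\Omega$ be a finite union of closed cubes that contains the given compact set in its interior. There is $d>0$ such that the image under $v$ of each component of $L$ has diameter larger than $d$. Let $\e$ be small compared with $d$. We triangulate $L$ finely and, using \eqref{miss}, translate it slightly so that its $1$-skeleton misses $Z$. The properties of $L$ just listed are preserved.

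A thin regular neighbourhood $M\subset\Omega$ of $L$ has the usual decomposition
\[
M=N\cup\bigcup_\sigma H_\sigma\cup\bigcup_\tau B_\tau .
\]
Here $N$ is a regular neighbourhood of the $1$-skeleton, so thin that it misses $Z$. For each triangle $\sigma$ there is a $2$-handle $H_\sigma\cong D_\sigma\times[-1,1]$, where $D_\sigma$ is a disc. These handles are disjoint, and $H_\sigma$ meets $N$ in the annulus $\partial D_\sigma\times[-1,1]\subset\partial N$. For each tetrahedron $\tau$ there is a ball $B_\tau$, whose boundary is a boundary component of $M_2:=N\cup\bigcup_\sigma H_\sigma$. If the triangulation is fine enough, all sets $v(H_\sigma)$ and $v(B_\tau)$ have diameter less than $\e$.

We will keep $v$ on $N$ and redefine it on the handles. Let $Y=\R^3\setminus\operatorname{int}v(N)$. This is a PL manifold with boundary $v(\partial N)$. By hypothesis $v^{-1}(v(x))=\{x\}$ for all $x\in N$, and so $v(D_\sigma)\subset Y$. The curves $v(\partial D_\sigma)\subset\partial Y$ are simple and pairwise disjoint.

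{\bf Step 2.} Exchange of discs. We recall a standard procedure. Let $\mathcal D$ and $\mathcal D'$ be finite families of properly embedded PL discs in $Y$. Assume that each family is disjoint and that all boundary curves are disjoint. After a small perturbation of $\mathcal D'$, the two families meet transversally in finitely many circles. Take a circle that is innermost on a disc $D\in\mathcal D$. It bounds a subdisc $\Delta\subset D$ whose interior misses all members of $\mathcal D'$, and it bounds a subdisc $\Delta'$ of some $D'\in\mathcal D'$. Replace $\Delta'$ by $\Delta$ and push the result slightly off $D$. The family $\mathcal D'$ remains embedded and disjoint, at least one circle disappears, and no new circle appears.

After finitely many exchanges all discs are disjoint. The family $\mathcal D$ and all boundary curves are unchanged. Each new $D'$ lies in an arbitrarily small neighbourhood of the union of the old $D'$ with the members of $\mathcal D$ that it met.

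{\bf Step 3.} Small disjoint discs. Consider the open cubes of side $4\e$ centred at the points of $2\e\Z^3$. They split into eight classes of pairwise disjoint cubes. Assign each $\sigma$ to one such cube $O$ with $v(D_\sigma)\subset O$. By Theorem~\ref{thm:Dehn}, the curve $v(\partial D_\sigma)$ bounds a properly embedded disc in $Y\cap O$. Adding one disc at a time and using Step~2, we make the discs assigned to $O$ disjoint without leaving $O$.

We now have eight disjoint families of discs of diameter at most $7\e$. We merge them by seven applications of Step~2, each time taking for $\mathcal D$ a family not yet used. Each application increases diameters by at most $15\e$. Hence the curves $v(\partial D_\sigma)$ bound pairwise disjoint, properly embedded discs in $Y$ of diameter at most $C\e$.

Thin regular neighbourhoods of these discs, widened within a thin collar of $\partial Y$, are disjoint $2$-handles attached along the annuli $v(\partial D_\sigma\times[-1,1])$. So $v|_N$ extends to a PL embedding $e$ of $M_2$ with $|e-v|\le C\e$.

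{\bf Step 4.} Filling in the balls. The sphere $e(\partial B_\tau)$ has diameter at most $C\e$. By Alexander's theorem it bounds a ball $B'_\tau$ of the same diameter. Each component of $M_2\setminus\partial B_\tau$ contains the $1$-skeleton of a component of $L$. Its image under $e$ is thus a connected set of diameter at least $d-C\e$ that misses $\partial B'_\tau$. For small $\e$, this image lies outside $B'_\tau$. In particular, each ball $B'_\tau$ misses the boundaries of all the others, so the balls are disjoint. Extending $e$ to homeomorphisms $B_\tau\to B'_\tau$, we obtain an embedding of $M$ with $|e-v|\le C\e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Suppose that $u$ is non-interpenetrating, and let $G\Subset\Omega$ be a finite union of balls. The degree is stable under uniform convergence, so $|\deg(u,G,\cdot)|\le1$ outside the null set $u(\partial G)$. By \eqref{degree} and exhaustion, a.e.\ point has at most one preimage. Hence $u$ is invertible a.e.

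Conversely, let $u$ be invertible a.e. Then $\Ha^2(\Sigma)=0$ by Proposition~\ref{prop:area}. Let $V$ be the set of points whose fibre is nonempty and compact, and put $U=u^{-1}(V)$ and $Z=\Omega\setminus U$. By Lemma~\ref{lem:fibres}, $V$ is open and $u:U\to V$ is proper. The set $Z$ is relatively closed and contained in $\Sigma$. By Lemma~\ref{lem:cell} and Theorem~\ref{thm:CE}, for each $\e>0$ there is a PL homeomorphism $v:U\to V$ with
\[
|v(x)-u(x)|<\min\{\e,\dist(x,\R^3\setminus U)\}.
\]
Setting $v=u$ on $Z$ gives a continuous map on $\Omega$ with $v(Z)\cap V=\emptyset$. By Proposition~\ref{prop:dehn}, $v$ is non-interpenetrating. Since $\e$ was arbitrary, so is $u$.
\end{proof}

\section{Proof of Theorem~\ref{thm:neg}}\label{sec:neg}

Let
\[
g(t)=t^3-3t,\qquad f(x)=x_1^2-x_2^2+g(x_3).
\]
The equation $g=1$ has simple roots $t_1\in(-1,0)$ and $t_2\in(1,2)$. Let $\gamma_+$ be the boundary of the flat disc
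\[
D=\{x:\ x_2=0,\ t_1\le x_3\le t_2,\ x_1^2\le1-g(x_3)\}\subset B_3 ,
\]
and let $\gamma_-$ be the image of $\gamma_+$ under $x\mapsto(x_2,x_1,-x_3)$. The curve $\gamma_-$ crosses the plane $\{x_2=0\}$ orthogonally at $(0,0,-t_1)$, which is an interior point of $D$, and at $(0,0,-t_2)\notin D$. Thus
\begin{equation}\label{hopf}
\gamma_+,\gamma_-\text{ form a Hopf pair,}\qquad f=\pm1\text{ on }\gamma_\pm .
\end{equation}
By \eqref{link}, the third component of an embedding cannot be close to $f$. The main step is to show that the third component of an almost everywhere invertible map of finite energy can.

\begin{proposition}\label{prop:map}
There is $r_0\ge4$ such that the following holds for
\[
X=\{x:\ x_1x_2=0,\ |x|\le r_0\}.
\]
Let $2\le p<\infty$ and $a>0$ satisfy \eqref{super}, and let $r,\e>0$. Then there is a continuous $\Phi\in W^{1,p}_{\rm loc}(\R^3,\R^3)$ such that
\begin{itemize}
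\item[(i)] $\Phi|_{\R^3\setminus X}$ is a smooth embedding with positive Jacobian, and $(\det\nabla\Phi)^{-a}\in L^1_{\rm loc}(\R^3)$;
\item[(ii)] $\|\Phi_3-f\|_{L^\infty(B_r)}+\|\Phi_3-f\|_{W^{1,2}(B_r)}<\e$;
\item[(iii)] if $U\supset X$ is the interior of a smoothly embedded closed ball, then some smooth orientation-preserving diffeomorphism of $\R^3$ agrees with $\Phi$ outside $U$.
\end{itemize}
\end{proposition}

We will first construct a Lipschitz map that collapses a part of $X$ onto a segment and admits every $a<1$. To reach the whole range \eqref{super}, we then turn the segment into a fractal curve by a map that expands almost equally in all three directions. Quasiconformal maps that raise dimension in this way are classical \cite{GV}. The next lemma gives a smooth version with the estimates we need.

\begin{lemma}\label{lem:snow}
Let $\ell\ge1$, $I=\{0\}\times[-\ell,\ell]$, $\delta(y)=\min\{1,\dist(y,I)\}$ and $0<\mu_-<\mu_+\le1/3$. There are continuous maps $\Psi_m:\R^3\to\R^3$, converging uniformly to the identity, with the following properties. The map $\Psi_m$ is the identity outside a neighbourhood of $I$ that shrinks to $I$ as $m\to\infty$. On $\R^3\setminus I$ it is a smooth embedding with
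\begin{equation}\label{snow}
|\nabla\Psi_m|\le C\delta^{-\mu_+},\qquad\det\nabla\Psi_m\ge c_m\delta^{-3\mu_-},
\end{equation}
where $c_m>0$ and $C$ is independent of $m$. Moreover, $\Psi_m$ is a uniform limit of smooth maps satisfying the first inequality.
\end{lemma}

\begin{proof}
{\bf Step 1.} Winding a thin tube into a helix. Let $\lambda\ge8$. The map
\[
y'=y_1+iy_2\mapsto(\tfrac12+\lambda y_1)e^{i\lambda^2y_2}
\]
is an orientation-preserving smooth embedding of the disc $\{|y'|\le\lambda^{-2}\}$ into the open unit disc. By the disc theorem \cite[Chapter 8]{Hirsch}, it is the restriction of the end map $\phi_1$ of a smooth isotopy $\phi_s$ of $\C$ with $\phi_0=\id$ and compact support in the unit disc. Choose a smooth function $\sigma$, compactly supported in the unit disc, with $|\sigma|\le1/4$ and $\sigma(y')=\lambda y_2$ for $|y'|\le\lambda^{-2}$. Put
\begin{gather*}
R(y',t)=(e^{i\lambda t}y',t),\qquad\chi_s(y',t)=(\phi_s(y'),\,t-s\sigma(y')),\\
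\psi^s=R\circ\chi_s\circ R^{-1}.
\end{gather*}
For $|w|\le\lambda^{-2}$ we have
\[
\psi^1(R(w,t))=\big((\tfrac12+\lambda w_1)e^{i\lambda t},\ t-\lambda w_2\big).
\]
In the cylindrical frame $e_r,e_\varphi,e_3$, the derivatives of this expression with respect to $w_1,w_2,t$ are
\[
\lambda e_r,\qquad-\lambda e_3,\qquad\lambda(\tfrac12+\lambda w_1)e_\varphi+e_3 .
\]
On the same tube, $\nabla R$ and its inverse are bounded independently of $\lambda$. So there is a numerical constant $C_0\ge1$ such that
\begin{equation}\label{sv}
\text{the singular values of $\nabla\psi^1$ lie in $[\lambda/C_0,\,C_0\lambda]$ for }|y'|\le\lambda^{-2}.
\end{equation}
Fix $\mu\in(\mu_-,\mu_+)$, put $N=\lambda^{1/\mu}\ge\lambda^3$, and fix $\lambda$ so large that
\[
N^{\mu_-}\le\lambda/C_0,\qquad C_0\lambda\le N^{\mu_+}.
\]

{\bf Step 2.} Cutting off and rescaling. The maps $\psi^s$ commute with the isometries $(y',t)\mapsto(e^{i\lambda\tau}y',t+\tau)$. Hence the velocity field of the isotopy $\psi^s$, which is supported in $\{|y'|<1\}$, is bounded together with its gradient. Multiply this field by $\beta(|t|-N^k\ell)$, where $\beta$ is a fixed smooth function with $\beta=1$ on $(-\infty,1/2]$ and $\beta=0$ on $[3/4,\infty)$. Let $\tilde\psi_k$ be the time-one map of the resulting field, and set
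\[
\psi_k(y)=N^{-k}\tilde\psi_k(N^ky),\qquad Z_k=\{|y'|\le N^{-k},\ |y_3|\le\ell+N^{-k}\}.
\]
The diffeomorphism $\psi_k$ is the identity outside $Z_k$ and so maps $Z_k$ onto itself. It satisfies $|\psi_k-\id|\le CN^{-k}$ and is bi-Lipschitz uniformly in $k$. The isotopy $\psi^s$ changes $t$ by at most $1/4$. Therefore $\tilde\psi_k=\psi^1$ on $N^kZ_{k+1}$, and the bounds \eqref{sv} hold for $\nabla\psi_k$ on $Z_{k+1}$.

{\bf Step 3.} Iteration. Let $\Psi_{m,n}=\psi_m\circ\dots\circ\psi_n$. Suppose that $y\in Z_k\setminus Z_{k+1}$ with $m\le k<n$, or that $y\in Z_k$ with $k=n$. The factors with index larger than $k$ are the identity near $y$. Each factor $\psi_j$ with $j<k$ is evaluated at a point of $Z_{j+1}$. So the singular values of $\nabla\Psi_{m,n}(y)$ lie between
\[
cN^{(k-m)\mu_-}\qquad\text{and}\qquad CN^{(k-m)\mu_+}.
\]
In particular $|\Psi_{m,n+1}-\Psi_{m,n}|\le CN^{(n-m)\mu_+}N^{-n}$. Hence $\Psi_{m,n}$ converges uniformly, as $n\to\infty$, to a map $\Psi_m$ with $|\Psi_m-\id|\le CN^{-m}$. Outside $Z_{n+1}$ this map agrees with the diffeomorphism $\Psi_{m,n}$. Finally, $\delta\le CN^{-k}$ on $Z_k$ and $\delta\ge N^{-k-1}$ outside $Z_{k+1}$, which gives the remaining assertions.
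\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
{\bf Step 1.} Collapsing a slit. We construct a Lipschitz map $P:\C\to\C$ with the following properties. It vanishes on $[-1,1]$, maps $\C\setminus[-1,1]$ diffeomorphically onto $\C\setminus\{0\}$, and is the identity outside a disc. It preserves the open upper and lower half-planes and the sign of real $\zeta$ with $|\zeta|>1$. Off the slit,
\begin{equation}\label{PJ}
\det\nabla P\ge c\min\{1,|P|\}.
\end{equation}

Let $q:\C\to\C$ be the identity outside the discs of radius $1/2$ about $\pm1$. In these discs let $q(\pm1+\rho e^{i\varphi})=\pm1+\nu(\rho)e^{i\varphi}$. Here $\nu$ is smooth, $\nu'(\rho)>0$ for $\rho>0$, $\nu(\rho)=\rho^2$ near $0$, and $\nu(\rho)=\rho$ near $1/2$. The map $q$ preserves the slit. On bounded sets, both singular values of $\nabla q$ are comparable to $|q^2-1|^{1/2}$. Off the slit, write
\[
q(\zeta)=\cosh(\xi+i\omega),\qquad\xi>0,\quad\omega\in\R/2\pi\Z .
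\]
Since $|\sinh(\xi+i\omega)|=|q^2-1|^{1/2}$, the diffeomorphism $\zeta\mapsto(\xi,\omega)$ has singular values comparable to $1$ on bounded sets. Choose a smooth $\alpha$ with $\alpha'>0$, $\alpha=\sinh$ near $0$ and $\alpha=\cosh$ on $[1,\infty)$, and put
\[
P(\zeta)=\alpha(\xi)\cos\omega+i\sinh\xi\,\sin\omega .
\]
The curves $\xi=\text{const}$ are mapped onto nested ellipses that fill $\C\setminus\{0\}$. The Jacobian with respect to $(\xi,\omega)$ is $\alpha'\sinh\xi\cos^2\omega+\alpha\cosh\xi\sin^2\omega$. For bounded $\xi$, this is comparable to $\xi$, and so is $|P|$. All the stated properties follow.

{\bf Step 2.} Bending the axis. Let $A=\{0\}\times\R$. Choose a smooth $\tilde g$ with $\tilde g'>0$ and $\tilde g(t)=g(t)$ for $|t|\ge2$, and put $k=g-\tilde g$. For $0<\eta<1$ let $\sigma_\eta(\zeta)=\chi(|\zeta|/\eta)\operatorname{Re}\zeta$, where $\chi$ is smooth with values in $[0,1]$, $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. Define
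\[
S(\zeta,t)=\big(\zeta+k(t),\ \sigma_\eta(\zeta+k(t))+\tilde g(t)\big).
\]
This is the shear $(\zeta,t)\mapsto(\zeta+k(t),t)$ followed by $(\zeta,t)\mapsto(\zeta,\sigma_\eta(\zeta)+\tilde g(t))$. Hence $S$ is an orientation-preserving diffeomorphism of $\R^3$, and it preserves $\operatorname{Im}\zeta$. Both $S$ and $S^{-1}$ are bounded on bounded sets, uniformly in $\eta$. So we can fix $\ell\ge1$, independently of $\eta$, such that the flat lens
\[
\Lambda=\{(\zeta,t):\ \zeta\in\R,\ |t|\le\ell,\ |\zeta|\le L(t)\},\qquad L(t)=\ell^2-t^2,
\]
satisfies
\begin{equation}\label{rect}
\Lambda':=S^{-1}(\Lambda)\supset\{(\zeta,t):\ \zeta\in\R,\ |\zeta|\le\max|k|,\ |t|\le2\}.
\end{equation}
Since $k(t)=0$ for $|t|\ge2$, it follows that $S^{-1}(\Lambda\cup A)=\Lambda'\cup A$.

{\bf Step 3.} Collapsing the lens. Let $I$ and $\delta$ be as in Lemma~\ref{lem:snow}, and put
\[
K(\zeta,t)=\begin{cases}\big(L(t)P(\zeta/L(t)),\,t\big)&\text{if }|t|<\ell,\\(\zeta,t)&\text{if }|t|\ge\ell.\end{cases}
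\]
The function $P(w)-\nabla P(w)w$ is bounded, so $K$ is Lipschitz. The map $K$ is the identity outside a compact set and near every point with $|t|=\ell$, $\zeta\ne0$. It sends $\Lambda$ onto $I$ and maps $\R^3\setminus\Lambda$ diffeomorphically onto $\R^3\setminus I$. Also $K^{-1}(A)=\Lambda\cup A$, and \eqref{PJ} gives $\det\nabla K\ge c\,\delta\circ K$.

Thus $G=(G',G_3):=K\circ S$ maps $\R^3\setminus\Lambda'$ diffeomorphically onto $\R^3\setminus I$, and $G^{-1}(A)=\Lambda'\cup A$. We claim that
\[
G'(\zeta,t)/\zeta\notin(-\infty,0]\qquad\text{for }(\zeta,t)\notin\Lambda'\cup A .
\]
If $\zeta$ is not real, then $G'$ lies in the same open half-plane as $\zeta$. If $\zeta$ is real, then $G'$ has the sign of $\zeta+k(t)$, which by \eqref{rect} is the sign of $\zeta$. This proves the claim. The principal argument $\vartheta$ of $G'/\zeta$ is therefore smooth outside $\Lambda'\cup A$.

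{\bf Step 4.} Lifting to a double cover. Consider the winding map $\Pi(\rho e^{i\varphi},t)=(\rho e^{2i\varphi},t)$. Off $A$ it is a smooth double cover with singular values $1,1,2$. Let $X_0=\Pi^{-1}(\Lambda')$; this is a compact subset of $\{x_1x_2=0\}$. Define
\[
\hat G(x)=\Big(|G'(\Pi x)|\,\frac{x'}{|x'|}\,e^{i\vartheta(\Pi x)/2},\ G_3(\Pi x)\Big),
\]
where the first entry is understood to be $0$ on $X_0\cup A$. Then $\hat G$ is continuous and proper, $\Pi\circ\hat G=G\circ\Pi$, and $\hat G$ commutes with $x\mapsto(-x',x_3)$. Consequently $\hat G$ maps $\R^3\setminus(X_0\cup A)$ diffeomorphically onto $\R^3\setminus A$. At a point of $A\setminus X_0$ we have $|x_3|>2$ and $|g(x_3)|>\ell$, so that $\hat G(x)=(x',g(x_3))$ nearby. Hence $\hat G$ is a diffeomorphism from $\R^3\setminus X_0$ onto $\R^3\setminus I$. The relation $\Pi\circ\hat G=G\circ\Pi$ also shows that $\hat G$ is locally Lipschitz and that $\det\nabla\hat G=(\det\nabla G)\circ\Pi$.

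Let $\Xi(x)=(\sqrt{|x'|^2+\eta^2}\,x',x_3)$, a smooth diffeomorphism that preserves $\{x_1x_2=0\}$, and put $v=\hat G\circ\Xi$. The set $\Xi^{-1}(X_0)$ is bounded uniformly in $\eta$. We fix $r_0\ge4$ so that it is contained in $X$. Since $\delta\circ\Pi=\delta$, on every ball $B$ we have
\begin{equation}\label{vJ}
|\nabla v|\le C,\qquad\det\nabla v\ge c\,\delta\circ v\qquad\text{a.e.},
\end{equation}
with constants depending on $B$ and $\eta$. A change of variables yields
\begin{equation}\label{int}
\int_B(\delta\circ v)^{-s}\dd x\le C\int_{v(B)}\delta^{-s-1}\dd y<\infty\qquad\text{for every }s<1 .
\end{equation}

{\bf Step 5.} The third component. We have
\[
v_3(x)=\sigma_\eta\big(\zeta_\eta(x)+k(x_3)\big)+\tilde g(x_3),\qquad\zeta_\eta(x)=\frac{(x')^2}{|x'|}\sqrt{|x'|^2+\eta^2}.
\]
As $\eta\to0$, this converges locally uniformly to $\operatorname{Re}(x')^2+g(x_3)=f(x)$. The gradients are locally bounded uniformly in $\eta$. They converge to $\nabla f$ wherever $x'\ne0$ and $(x')^2+k(x_3)\ne0$, hence a.e. We fix $\eta$ so that $v$ satisfies (ii) with $\e/2$ in place of $\e$.

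{\bf Step 6.} Improving the Jacobian. By \eqref{super} we can choose $0<\mu_-<\mu_+\le1/3$ with
\[
p\mu_+<1,\qquad a(1-3\mu_-)<1 .
\]
Let $\Phi=\Psi_m\circ v$. This map is continuous and proper, and it is a smooth embedding with positive Jacobian outside $X$. By \eqref{snow} and \eqref{vJ}, on every ball,
\[
|\nabla\Phi|^p\le C(\delta\circ v)^{-p\mu_+},\qquad(\det\nabla\Phi)^{-a}\le C_m(\delta\circ v)^{-a(1-3\mu_-)} .
\]
Both right-hand sides are integrable by \eqref{int}. The last assertion of Lemma~\ref{lem:snow} shows that $\Phi$ is a uniform limit of a sequence bounded in $W^{1,p}_{\rm loc}$. So $\Phi\in W^{1,p}_{\rm loc}$, and (i) holds. As $m\to\infty$, we have $\Psi_m\circ v\to v$ uniformly and, by dominated convergence, in $W^{1,p}_{\rm loc}$. Thus (ii) holds for large $m$.

{\bf Step 7.} Boundary values. Let $U$ be as in (iii). Since $\Phi$ is proper, $\Phi(\R^3\setminus U)$ is a closed, connected, unbounded three-dimensional submanifold with boundary $\Phi(\partial U)$. It is therefore the closed exterior of this smooth sphere. By Alexander's theorem the sphere bounds a smooth ball, and by \cite{Smale} the map $\Phi|_{\partial U}$ extends to a diffeomorphism of $\overline U$ onto that ball. By the uniqueness of collars \cite[Chapter 8]{Hirsch}, the extension can be chosen to join $\Phi$ smoothly along $\partial U$.
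\end{proof}

To prove Theorem~\ref{thm:neg}, we let the body consist of two thin crossing plates around $X$.

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
{\bf Step 1.} The boundary value problem. If $p\le3$, we increase $p$ to a value slightly above $3$; this preserves \eqref{super} and \eqref{growth}. Put $s=p$. Fix $\Phi$ from Proposition~\ref{prop:map} with $|\Phi_3-f|<1/8$ on $B_4$.

The $h$-neighbourhood $X_h$ of $X$ is the union of two convex open sets containing the origin. So it is star-shaped, with a continuous radial function that increases strictly with $h$. A smooth function between the radial functions of $X_h$ and $X_{2h}$ defines a smooth star-shaped domain $\Omega_h$ with $X_h\subset\Omega_h\subset X_{2h}$. Let $b$ be the diffeomorphism provided by Proposition~\ref{prop:map}(iii) for $U=\Omega_h$. Then $\Phi|_{\Omega_h}\in\A_b$. Since $W(\nabla\Phi)$ is locally integrable and $|\Omega_h|\to0$, we have $E(\Phi)\to0$ as $h\to0$. This proves (i).

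{\bf Step 2.} Deformations of small energy. By \eqref{hopf} there is $\rho\in(0,1/2)$ such that, whenever $|z_\pm|<2\rho$, the curve $\gamma_-+z_-$ meets $D+z_+$ exactly once, transversally and in the interior, and $\pm\Phi_3\ge3/4$ on $\gamma_\pm+z_\pm$. For $h<\rho$ let
\[
T_+=(-\rho,\rho)\times(-h,h)\times(-\rho,\rho),\qquad T_-=(-h,h)\times(-\rho,\rho)^2 .
\]
Then $D+T_+$ and $\gamma_-+T_-$ are contained in $\Omega_h$, and $|T_\pm|=8\rho^2h$.

Let $u\in\A_b$ and $w=u_3-\Phi_3\in W^{1,2}_0(\Omega_h)$. Every line with direction $(1,1,0)$ meets $\Omega_h$ in a set of length at most $Ch$. Hence $\|w\|_{L^2}\le Ch\|\nabla w\|_{L^2}$. By \eqref{trace} and \eqref{growth},
\begin{align*}
\frac1{|T_\pm|}\int_{T_\pm}\esssup_t|w(\gamma_\pm(t)+z)|^2\dd z&\le C\int_{\Omega_h}|\nabla w|^2\dd x\\
&\le C_1E(u)+C_1\int_{\Omega_h}(1+|\nabla\Phi|^2)\dd x,
\end{align*}
where $C_1$ does not depend on $h$. Put $\kappa=1/(32C_1)$. If $h$ is small and $E(u)\le\kappa$, the right-hand side is less than $1/16$. Then $|w|\le1/4$, and so $\pm u_3\ge1/2$, a.e.\ on $\gamma_\pm+z$ for all $z$ in a subset of $T_\pm$ of positive measure. Thus $u$ unlinks.
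\end{proof}

\section{Application to elastic bodies and plates}\label{sec:appl}

\subsection{The model energy}
For the density \eqref{model} with $3<p<\infty$, the functional $E$ attains its minimum on $\A_b$ whenever $\Omega$ is a smooth bounded domain \cite{Ball77,Ball81}. Theorems~\ref{thm:pos} and \ref{thm:neg} therefore give the following equivalence.

\begin{corollary}[to Theorems~\ref{thm:pos} and \ref{thm:neg}]
Let $W$ be given by \eqref{model} with $3<p<\infty$ and $a>0$. The following are equivalent:
\begin{itemize}
\item[(i)] $a\ge p/(p-3)$;
\item[(ii)] on every bounded open set, every almost everywhere invertible deformation of finite energy is non-interpenetrating;
\item[(iii)] for every smooth bounded domain and every smooth orientation-preserving diffeomorphism $b$, some minimizer of $E$ in $\A_b$ is non-interpenetrating.
\end{itemize}
\end{corollary}

\subsection{Rubber-like bodies of arbitrary shape}
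Consider the compressible neo-Hookean and Mooney--Rivlin densities
\begin{equation}\label{MR}
W(F)=\alpha|F|^2+\beta|\cof F|^2+H(\det F),\qquad\alpha>0,\quad\beta\ge0 .
\end{equation}
We assume that $H$ is continuous on $(0,\infty)$ and that $-C\le H(t)\le C(t^{-1}+t^m)$ for some $m\ge1$. This includes the Ciarlet--Geymonat choice $H(t)=c_1t^2-c_2\log t$. For these materials, a large uniaxial stretch can take over the role of the thin domain. The proof uses a harmonic cubic of the kind employed by Wood \cite{Wood}.

\begin{theorem}\label{thm:rubber}
Let $W$ be as in \eqref{MR}, and let $\Omega\subset\R^3$ be any nonempty bounded open set. There are a smooth orientation-preserving diffeomorphism $b$ of $\R^3$ and a map $u_*\in\A_b\cap W^{1,4}(\Omega,\R^3)$ of finite energy with the following property. Every $u\in b+W^{1,2}_0(\Omega,\R^3)$ with $\det\nabla u>0$ a.e.\ and $E(u)\le E(u_*)+1$ unlinks.
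\end{theorem}

\begin{proof}
{\bf Step 1.} A harmonic function with linked level sets. We may assume $0\in\Omega$. Choose $\tau>0$ and a smooth positive function $\omega$ on $\R$ with $\omega(x_3)^2=1-3\tau x_3$ for $x\in\Omega$. For $\rho>0$ define the diffeomorphism
\[
\Theta(x)=\Big(\frac{\omega(x_3)x_1}{\sqrt{\tau\rho^3}},\ \frac{x_2}{\sqrt{\tau\rho^3}},\ \frac{x_3}{\rho}\Big).
\]
Fix $\rho$ so small that $\Theta(\Omega)\supset\overline{B_{r_0+1}}$. On $\Omega$, the function
\[
\varphi=f\circ\Theta=\frac{(1-3\tau x_3)x_1^2-x_2^2+\tau x_3^3}{\tau\rho^3}-\frac{3x_3}{\rho}
\]
is harmonic. It equals $\pm1$ on the curves $\Theta^{-1}(\gamma_\pm)$, which form a Hopf pair in $\Omega$. We apply \eqref{trace} to these curves, with a small ball as the set of translations. This gives $\eta_0>0$ such that, for all $M>0$,
\begin{equation}\label{stable}
\|M^{-1}u_3-\varphi\|_{W^{1,2}(\Omega)}<\eta_0\quad\Longrightarrow\quad u\text{ unlinks}.
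\end{equation}

{\bf Step 2.} The boundary data. Let $\eta>0$. Apply Proposition~\ref{prop:map} with $a=1$ and $p=\max\{4,3m\}$, in such a way that $v=\Phi\circ\Theta$ satisfies $\|v_3-\varphi\|_{W^{1,2}(\Omega)}<\eta$. Let $b_0$ be a diffeomorphism that agrees with $\Phi$ outside $B_{r_0+1}$. For $M\ge1$ put
\[
F_M=\operatorname{diag}(M^{-1/2},M^{-1/2},M),\qquad b=F_M\,b_0\circ\Theta,\qquad u_*=F_Mv .
\]
Then $u_*\in\A_b$. Since $\det F_M=1$ and $|\cof F_M|^2\le3M$,
\[
E(u_*)\le\alpha M^2\int_\Omega|\nabla v_3|^2\dd x+C_\eta M .
\]

{\bf Step 3.} Conclusion. Let $u$ be as in the statement, and let $w=M^{-1}u_3-v_3\in W^{1,2}_0(\Omega)$. As $E(u)\ge\alpha\int_\Omega|\nabla u_3|^2-C$, we obtain
\[
\int_\Omega|\nabla v_3+\nabla w|^2\dd x\le\int_\Omega|\nabla v_3|^2\dd x+C_\eta/M .
\]
Since $\varphi$ is harmonic, $\int_\Omega\nabla\varphi\cdot\nabla w=0$. Hence
\[
\|\nabla w\|_{L^2}^2\le2\eta\|\nabla w\|_{L^2}+C_\eta/M .
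\]
For large $M$ this gives $\|\nabla w\|_{L^2}\le3\eta$. By Poincar\'e's inequality, $\|M^{-1}u_3-\varphi\|_{W^{1,2}(\Omega)}\le C(\Omega)\eta$. We choose first $\eta$ small and then $M$ large, and apply \eqref{stable}.
\end{proof}

\subsection{The Lavrentiev phenomenon}

\begin{corollary}[to Theorems~\ref{thm:pos}, \ref{thm:neg} and \ref{thm:rubber}]\label{cor:lav}
Let $W$, $\Omega$ and $b$ be as in Theorem~\ref{thm:neg} with $\e<\kappa$, or as in Theorem~\ref{thm:rubber}. Assume also that $W(F)\ge c(\det F)^{-1}-C$. Then, for some $s>3$,
\[
\inf\{E(u):\ u\in\A_b\cap W^{1,s}\}<\inf\{E(u):\ u\in\A_b\cap W^{1,\infty}_{\rm loc}\}<\infty .
\]
In particular, such a gap occurs for \eqref{model} whenever $p>3$ and $1\le a<p/(p-3)$.
\end{corollary}

\begin{proof}
The second infimum is at most $E(b)$. A locally Lipschitz map in $\A_b$ of finite energy satisfies the hypotheses of Theorem~\ref{thm:pos} with $p=\infty$ and $a=1$. It is therefore non-interpenetrating, and by Lemma~\ref{lem:loops} it does not unlink. So its energy exceeds $\kappa$ in the first case, and $E(u_*)+1$ in the second.
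\end{proof}

\subsection{Plates}
We return to the setting of \cite{OR}. Let $S\subset\R^2$ be open and bounded, $\Omega=S\times(-1/2,1/2)$, and
\[
I_h(y)=\int_\Omega W\big(\partial_1y,\partial_2y,h^{-1}\partial_3y\big)\dd x .
\]
Assume that $W(F)=+\infty$ for $\det F\le0$, and that otherwise $W(F)\ge c(|F|^p+(\det F)^{-a})-C$, where $p<\infty$ and $a$ satisfy \eqref{sub}. For such materials the energy bound $h^{1+\e}$ of \cite{OR} can be dropped. In particular, the membrane scaling is covered.

\begin{corollary}[to Theorem~\ref{thm:pos}]
Let $y_h$ be invertible a.e.\ with $I_h(y_h)<\infty$. Suppose that $y_h\rightharpoonup u$ in $W^{1,p}(\Omega,\R^3)$, where $u$ does not depend on $x_3$. Then $u:S\to\R^3$ is a uniform limit of embeddings on every compact subset of $S$. In particular, if $U_1,U_2\Subset S$ are disjoint simply connected Lipschitz domains, then $u|_{U_2}$ does not interpenetrate $u|_{U_1}$ in the sense of \cite[Definition 2]{OR}.
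\end{corollary}

\begin{proof}
Since $p>3$, we have $y_h(\cdot,0)\to u$ locally uniformly. Each $y_h$ is non-interpenetrating by Theorem~\ref{thm:pos}, and the first claim follows by restriction to the midplane.

Interpenetration in the sense of \cite{OR} provides an extension $\hat u_1$ of $u|_{U_1}$ to the boundary of $U_1\times[0,1]$. The added part of this closed surface has positive distance from $u(U_2)$, and the degree of $\hat u_1$ takes two different values on $u(U_2)$. Let $e$ be an embedding of $\overline{U_1}\cup\overline{U_2}$ close to $u$. The closed surface $\hat u_1(x)+(e-u)(x')$ then misses the connected set $e(U_2)$, while its degree still takes two different values on that set. This is impossible.
\end{proof}

\end{document}
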